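\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\cR}{\mathcal{R}}

\title[Divisibility and end sums of exotic $\R^4$'s]{Seiberg--Witten divisibility and the end-sum monoid of exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
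We embed the supernatural numbers in the monoid of exotic $\R^4$'s so that multiplication becomes end sum and divisibility becomes embeddability.
This determines which partially ordered sets occur in Gompf's order of compact equivalence classes.
The invariant we use is the divisibility that a compact set forces on the Seiberg--Witten invariants of manifolds containing it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In \cite{G85}, Gompf made the set $\cR$ of oriented diffeomorphism types of smooth manifolds homeomorphic to $\R^4$ into a commutative monoid under end sum $\natural$.
This set also carries a preorder \cite{G93}: $R\leq R'$ if every compact codimension zero submanifold of $R$ has an orientation-preserving smooth embedding in $R'$.
Two elements are \emph{compactly equivalent} if $R\le R'\le R$, and $\leq$ is a partial order on the equivalence classes.

Gompf found a family $R_{m,n}$, with $m,n\in\{0,1,\dots,\infty\}$, in which $R_{m,n}$ embeds in $R_{m',n'}$ exactly when $m\leq m'$ and $n\leq n'$.
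Taubes's theorem on periodic ends \cite{Tau87} allows two real parameters in place of $m$ and $n$; see \cite[Section 9.4]{GS}.
In both families the two parameters correspond to the two orientations.
Taylor's invariant \cite{Tay} gives a numerical measure of size.
The small exotic $\R^4$'s of \cite{DF}, and those recently distinguished by end Floer homology \cite{EHL,EW}, embed in $\R^4$, so they all lie in one compact equivalence class.
We know of no earlier family with more than two independent parameters for the order $\leq$.
This leaves the problem of how many independent directions the monoid has, and of which partial orders occur in it.
We solve both parts.

A \emph{supernatural number} is a formal product $s=\prod_p p^{s_p}$ over all primes, with $s_p\in\{0,1,\dots,\infty\}$.
Products, divisibility and least common multiples are defined exponent by exponent.

\begin{thm}\label{main}
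There are manifolds $R_s\in\cR$, indexed by the supernatural numbers, such that $R_1$ is the standard $\R^4$ and $R_s\natural R_t\cong R_{st}$.
The following conditions are equivalent.
\begin{enumerate}
\item $s$ divides $t$.
\item $R_s$ has an orientation-preserving smooth embedding in $R_t$.
\item $R_s\leq R_t$.
\end{enumerate}
\end{thm}

\begin{cor}\label{free}
The monoid $\cR$ contains a free commutative monoid on continuum many generators whose elements are pairwise compactly inequivalent.
\end{cor}

\begin{cor}\label{poset}
A partially ordered set embeds in the set of compact equivalence classes of $\cR$ if and only if it embeds in the power set of $\N$, ordered by inclusion.
\end{cor}

These results come from a statement about compact manifolds.
In Section \ref{marked} we fix a Stein domain $D$ with two $2$-handles.

\begin{thm}\label{pieces}
For each integer $n\geq 1$ there is a compact submanifold $B_n$ of some $U_n\in\cR$ with the following properties.
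\begin{enumerate}
\item If a closed connected oriented $4$-manifold $X$ with $b^+(X)>1$ contains disjoint copies of $D,B_{n_1},\dots,B_{n_k}$, then every Seiberg--Witten invariant of $X$ is divisible by $n_1\cdots n_k$.
\item For all $n_1,\dots,n_k$ there is such an $X$, containing disjoint copies of $D,U_{n_1},\dots,U_{n_k}$, whose Seiberg--Witten invariants have greatest common divisor $n_1\cdots n_k$.
\end{enumerate}
\end{thm}

We do not remove $D$ from (1) in general.
At the prime $2$, the connected sum formula for the Bauer--Furuta invariant \cite{BF,Bau} can take its place.

\begin{thm}\label{k3}
Let $n$ be even.
Then $B_n$ does not embed in any closed connected oriented $4$-manifold with $b_1=0$ and $b^+\equiv 3\pmod 4$ that has an odd Seiberg--Witten invariant of virtual dimension zero.
In particular, $R_2$ embeds in a closed simply connected $4$-manifold with nonzero Seiberg--Witten invariant, but in no homotopy K3 surface.
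\end{thm}

The manifold $B_n$ is obtained from a manifold $B_0$ by $1/n$-surgery on a null-homologous torus.
The surgery formula of Morgan, Mrowka and Szab\'o \cite{MMS} then expresses an invariant of $X$ as a constant term plus a multiple of $n$, as in the reverse engineering method of \cite{FPS}.
We force the constant term to vanish by putting the trace of a topologically slice knot in $B_0$.
Such traces are a standard source of exotic $\R^4$'s \cite{G85,GS}, and the vanishing argument is Yasui's \cite{Y}.

The main difficulty is that the torus and the trace must intersect.
If they were disjoint, the trace would survive the surgery and all invariants would vanish.
We therefore have to engulf their union in a topological ball inside a manifold where the surgery still changes the invariants (Proposition \ref{engulf}).
For a torus alone, the coexistence of these two properties was observed by Hoffman and Sunukjian \cite{HS}.

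Section 2 collects the background and defines our invariant.
Section 3 constructs $U_n$ and $B_n$.
Section 4 computes the invariant and proves the results stated above.

\section{Settings}
Manifolds are oriented, and they are smooth unless called topological.
Codimension zero embeddings preserve orientation.
We write $\nu S$ for a tubular neighborhood of $S$.

\subsection{End sums}\label{endsums}
For a countable family $V_i\in\cR$, the end sum $\natural_i V_i\in\cR$ is formed by attaching the $V_i$ to the standard $\R^4$ along a locally finite family of rays.
It does not depend on the rays or on the order and grouping of the summands \cite[Appendix]{G85}, \cite{CG}.
The empty sum is $\R^4$.
We need two facts that follow from the construction.
\begin{enumerate}
\item[(E1)] The sum contains disjoint copies of the $V_i$, and it contains the end sum of any subfamily.
\item[(E2)] Every compact subset of the sum lies in a submanifold diffeomorphic to a boundary sum $K_1\natural\cdots\natural K_k$. Here the $K_a$ are compact connected submanifolds of distinct summands, and each $\partial K_a$ is connected.
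\end{enumerate}

\subsection{Seiberg--Witten invariants}
Let $X$ be a closed connected $4$-manifold with $b^+(X)>1$.
We write $\SW_X(\s)\in\Z$ for the invariant of a spin$^c$ structure $\s$, with no classes of $H_1(X)$ inserted.
When $X$ is simply connected, we regard $\SW_X$ as an element of the group ring of $H^2(X;\Z)$.
Define the \emph{content} of $X$ by
\[
c(X)=\gcd\{\SW_X(\s)\}_{\s}\in\Z_{\geq0}.
\]
Thus $c(X)=0$ means that all the invariants vanish.

If $X$ is symplectic, then $c(X)=1$ \cite{Tau94}, and its basic classes have virtual dimension zero \cite{Tau96}.
This applies to the elliptic surfaces $E(m)$ with $m\geq2$.
The blow-up formula \cite{FS95} gives $c(X\#\CPb)=c(X)$.
We also use the following four results.

\begin{thm}[{\cite[Lemma 5.1]{FS95}, \cite[Theorem 1.1]{Fr}}]\label{sphere}
If $X$ contains an embedded sphere of square zero whose homology class has infinite order, then the Seiberg--Witten and Bauer--Furuta invariants of $X$ vanish.
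\end{thm}

A \emph{cusp neighborhood} is the $0$-trace of the right-handed trefoil.
Adding a $2$-handle along a meridian with framing $-2$ gives the \emph{nucleus} $N$, which is simply connected.
The second handle gives a sphere, the \emph{section}, that meets each fiber once.
Call a torus in a simply connected manifold \emph{good} if it is a regular fiber of a cusp neighborhood and has simply connected complement.
A regular fiber of an embedded nucleus is good.

\begin{thm}[{\cite[Section 2]{FS98}}]\label{product}
Let $X_1,X_2$ be closed and simply connected, with $b^+>1$, and let $F_i\subset X_i$ be good tori.
Their fiber sum $X$ is simply connected, and
\[
\SW_X=\pm\,\SW_{X_1}\cdot\SW_{X_2}\cdot(t^{1/2}-t^{-1/2})^2,\qquad t=\exp(2[F_1]).
\]
\end{thm}

The basic classes of $X_i$ lie in $[F_i]^\perp$, which injects into $H_2(X)$.
Gauss's lemma therefore gives
\begin{equation}\label{gauss}
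c(X)=c(X_1)\,c(X_2).
\end{equation}
A parallel copy of $F_1$ is again good in $X$, so this operation can be iterated.

Let $L\subset S^3$ be a two-component link with linking number zero.
Glue two copies of $E(2)\setminus\nu F$, where $F$ is a regular fiber, to $S^1\times(S^3\setminus\nu L)$.
Match $S^1\times(\text{meridian})$ with the fiber, and match the longitude with the meridian of the fiber.
Call the result $Y_L$.

\begin{thm}[{\cite[Theorem 3.3]{FS98}}]\label{link}
The manifold $Y_L$ is simply connected, and
\[
\SW_{Y_L}=\pm\,\Delta_L(t_1,t_2)\,(t_1^{1/2}-t_1^{-1/2})(t_2^{1/2}-t_2^{-1/2}).
\]
Here $\Delta_L$ is the symmetrized Alexander polynomial, and $t_i=\exp(2[F_i])$ for the two fibers $F_i$.
\end{thm}

Finally, let $M$ be compact and connected, with $\partial M=T^3$ and $b^+(M)>1$.
For a primitive class $a\in H_1(\partial M)$, let $M(a)$ be the filling by $T^2\times D^2$ in which $\partial D^2$ represents $a$.
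For a spin$^c$ structure $\s$ on $M$ whose Chern class vanishes on $\partial M$, put
\[
\mathcal F(a,\s)=\sum_{\s'|_M\cong\s}\SW_{M(a)}(\s').
\]

\begin{thm}[{\cite[Theorem 1.1]{MMS}}]\label{mms}
If $\mu,\gamma$ are part of a basis of $H_1(\partial M)$, then
\[
\mathcal F(\mu+n\gamma,\s)=\pm\mathcal F(\mu,\s)\pm n\,\mathcal F(\gamma,\s).
\]
\end{thm}

Suppose that the core torus of $M(a)$ is null-homologous.
Then every spin$^c$ structure on $M(a)$ has vanishing Chern class on $\partial M$ and is determined by its restriction to $M$.
In that case the sum $\mathcal F(a,\s)$ has at most one term.

\subsection{Marked manifolds and the content of an exotic $\R^4$}\label{marked}
Let $J$ be the untwisted positive Whitehead double of the right-handed trefoil.
It has Alexander polynomial $1$ and unknotting number one.
It also has a Legendrian representative with $tb=1$ \cite{AM}.
Let $Q^+$ be the $0$-trace of $J$, and let $Q$ be the $0$-trace of its mirror image.
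Let $D$ be obtained from $Q^+$ by attaching a $2$-handle along a meridian of $J$ with framing $-2$.

\begin{defn}
A \emph{marked manifold} is a closed connected $4$-manifold $X$ with $b^+(X)>1$, together with an embedded copy of $D$.
\end{defn}

\begin{lem}\label{Z}
There is a simply connected symplectic marked manifold $Z$ containing a nucleus disjoint from $D$.
\end{lem}
\begin{proof}
The boundary sum $D\natural N$ is a simply connected Stein domain with $b^+=2$, because each handle has framing $tb-1$ \cite{G98}.
Every closed contact $3$-manifold has a simply connected concave symplectic cap \cite{EMM}.
Attach such a cap to $D\natural N$.
\end{proof}

The next lemma uses the argument of \cite[Section 2]{Y}.

\begin{lem}\label{vanish}
Suppose that a closed connected $4$-manifold $X$ contains disjoint copies of $D$ and $Q$.
Then $X$ contains an embedded sphere of square zero whose class has infinite order.
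In particular, $c(X)=0$ if $b^+(X)>1$.
\end{lem}
\begin{proof}
Joining $Q^+\subset D$ to $Q$ by an arc embeds $Q^+\natural Q$ in $X$.
Sliding one $2$-handle over the other gives a $0$-framed handle attached along the slice knot $J\#(-J)$.
We obtain a sphere of square zero in the class $u\pm v$, where $u$ and $v$ generate $H_2(Q^+)$ and $H_2(Q)$.
The second handle of $D$ gives a class $u'\in H_2(D)$ with $u'\cdot u=1$ and $u'\cdot v=0$.
Hence $u\pm v$ has infinite order, and Theorem \ref{sphere} applies.
\end{proof}

We regard the integer $0$ as the supernatural number $\prod_p p^\infty$.

\begin{defn}
For a compact $4$-manifold $B$ with boundary, let $\delta(B)$ be the greatest common divisor of the numbers $c(X)$, taken over all marked manifolds $X$ such that $B$ embeds in $X\setminus D$.
If there is no such $X$, put $\delta(B)=0$.
The \emph{content} of $R\in\cR$ is the supernatural number
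\[
\delta(R)=\operatorname{lcm}\{\delta(B)\mid B\subset R\text{ a compact codimension zero submanifold}\}.
\]
\end{defn}

It is immediate that
\begin{equation}\label{monotone}
R\leq R'\quad\Longrightarrow\quad \delta(R)\text{ divides }\delta(R').
\end{equation}

\section{Construction}
The construction has three steps.
\begin{enumerate}
\item We find a closed manifold $X$ that contains a copy of $Q$ and a null-homologous torus $T$, such that $1/n$-surgery on $T$ gives content $n$.
\item We show that $Q\cup T$ lies in an open set homeomorphic to $\R^4$ after a fiber sum that preserves these contents.
\item We perform the surgery inside that open set.
\end{enumerate}

\subsection{A torus and a knot trace}\label{torus}
Let $x\cup y\cup z$ be the Borromean rings.
For $n\geq0$, let $L_n\subset S^3$ be the image of $x\cup y$ after $1/n$-surgery on the unknot $z$.
Then $L_0$ is the unlink and $L_1$ is a Whitehead link.
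In general, $L_n$ is obtained by putting $n$ full twists in two oppositely oriented strands of $x$.
By the skein relation, $\Delta_{L_n}$ is an affine function of $n$, so
\[
\Delta_{L_n}=\pm n\,(t_1^{1/2}-t_1^{-1/2})(t_2^{1/2}-t_2^{-1/2}).
\]
In $Y_{L_n}$, each fiber $F_i$ has a dual surface formed from a punctured section and a Seifert surface.
In particular $[F_i]\neq0$, and Theorem \ref{link} gives $c(Y_{L_n})=n$.

The surface $E(2)$ contains two disjoint nuclei \cite{GM}.
In the first copy of $E(2)$, take $F$ to be a regular fiber of one nucleus $N_1$, and denote the other nucleus by $N$.
Let $C\subset N$ be its cusp neighborhood.
Put
\[
X=Y_{L_0}\#2\CPb,\qquad T=S^1\times z\subset X,
\]
where the blow-ups are made away from $T$ and $N$.
Let $e$ be the second exceptional sphere.

On $\partial\nu T$, let $\mu$ be the meridian of $z$, let $\gamma$ be its longitude, and let $\beta$ be the $S^1$ factor.
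Write $X(n)$ for the surgery on $T$ that kills $\mu+n\gamma$.
The linking numbers of the Borromean rings vanish, so $X(n)=Y_{L_n}\#2\CPb$.
Thus $X(n)$ is simply connected and
\begin{equation}\label{cn}
c(X(n))=n.
\end{equation}

The curve $\gamma$ bounds a surface $\Sigma$ in the exterior of the Borromean rings.
The torus $T'=\beta\times\gamma$ therefore bounds $S^1\times\Sigma$ in $X\setminus\Int\nu T$.
The class dual to $S^1\times\Sigma$ takes the values $\pm1,0,0$ on $\mu,\beta,\gamma$.

The two copies of $E(2)\setminus\nu F$ are simply connected.
They kill $\beta$ and the meridians of $x$ and $y$, while the longitudes of $x$ and $y$ do not link $z$.
Van Kampen's theorem gives
\begin{equation}\label{piT}
\pi_1(X\setminus T)\cong\pi_1(S^3\setminus z)\cong\Z.
\end{equation}

\begin{lem}\label{trace}
There is an embedding $Q\subset X\setminus(N\cup e)$ such that $H_2(Q)\to H_2(X)$ is zero and $\pi_1(X\setminus Q)\cong\Z$.
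\end{lem}
\begin{proof}
The exterior of $L_0$ is a connected sum of two solid tori.
Hence $Y_{L_0}$ is obtained from two copies of $E(2)$ by removing a neighborhood of a circle from each and gluing the boundaries.
Both circles are null-homotopic, and the first is null-homotopic inside $N_1$.
Removing a neighborhood of such a circle amounts to a connected sum with $S^2\times D^2$.
So $Y_{L_0}$ has an $S^2$-bundle over $S^2$ as a connected summand, disjoint from $N$.
Together with the first blow-up, this gives a summand $\CP\#2\CPb$ of $X$ disjoint from $N\cup e$.

Since $J$ has unknotting number one, its mirror image and $J$ itself each arise from an unknot $O$ by blowing down a $(\pm1)$-framed unknot $O'$ with linking number zero with $O$.
Build $\CP$ or $\CPb$ as $B^4\cup h\cup B^4$, where $h$ is attached along $O'$.
A neighborhood of the standard disk for $O$, together with the last $B^4$, is a null-homologous $0$-trace.
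For one choice of orientation this trace is $Q$.
Its complement is $S^1\times B^3$ with a $2$-handle attached along a null-homologous curve, and so has fundamental group $\Z$.
Both orientations of $\CP$ occur as summands of $X$, and the lemma follows.
\end{proof}

Isotope $Q$ in $X\setminus(N\cup e)$ so that $T$ misses its $0$-handle and meets its $2$-handle in parallel copies of the cocore.
Let $\mu_T$ and $\mu_Q$ be meridians of $T$ and of the core of that handle.

\begin{lem}\label{abelian}
After a further isotopy of $Q$ in $X\setminus(N\cup e)$, we have $Q\cap T\neq\emptyset$, and $\pi_1(X\setminus(Q\cup T))$ is free abelian with basis $\mu_T,\mu_Q$.
\end{lem}
\begin{proof}
The group $G=\pi_1(X\setminus(Q\cup T))$ is finitely generated, and it is normally generated by $\mu_T$ and $\mu_Q$.
It is therefore generated by finitely many conjugates $a_i$ of $\mu_T$ and $b_j$ of $\mu_Q$.
A finger move of the $2$-handle through $T$, along a suitable arc, adds any prescribed relation $[a_i,b_j]=1$ \cite{Cas}.
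The arcs can be chosen to miss $N\cup e$.
Perform these moves for all $i,j$, and keep the name $G$ for the new group.

The subgroups $G_T=\langle a_i\rangle$ and $G_Q=\langle b_j\rangle$ now commute and generate $G$.
Hence they are normal and their intersection is central.
Moreover,
\[
G_Q/(G_T\cap G_Q)\cong G/G_T\cong\pi_1(X\setminus Q)\cong\Z,
\]
so $G_Q$ is abelian.
By \eqref{piT}, the same argument applies to $G_T$.
Thus $G$ is abelian.
Since $T$ and $Q$ are null-homologous, duality shows that $H_1(X\setminus(Q\cup T))$ is free on the two meridians.
\end{proof}

Put $A=Q\cup\nu T$.
This is the plumbing of $T^2\times D^2$ with the $2$-handle of $Q$ at $r$ positive and $r$ negative points, for some $r\geq1$.
Inclusion induces a homomorphism
\[
\ell\colon H_1(\partial A)\longrightarrow H_1(X\setminus\Int A)=\Z\mu_T\oplus\Z\mu_Q.
\]

\subsection{Engulfing in a topological ball}
We first embed $A$ topologically in $S^4$ with the same peripheral data.

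\begin{lem}\label{model}
There is a topological embedding $j\colon A\to S^4$, with bicollared boundary, satisfying the following conditions.
\begin{enumerate}
\item The torus $j(T)$ is unknotted.
\item The group $\pi_1(S^4\setminus j(\Int A))$ is free abelian with basis $\mu_T,\mu_Q$.
\item The induced map $\ell'\colon H_1(\partial A)\to\Z\mu_T\oplus\Z\mu_Q$ equals $\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
A knot with Alexander polynomial $1$ bounds a flat topological disk in $B^4$ whose complement has fundamental group $\Z$ \cite[Section 11.7]{FQ}.
So $Q$ embeds topologically in $S^4$ with complementary group $\Z$.
Place an unknotted torus in a ball disjoint from this copy of $Q$.
The complement of the two has fundamental group $\Z*\Z$.
One finger move of the $2$-handle through the torus makes this group abelian.
After $r-1$ further finger moves, we have an embedding $j$ satisfying (1) and (2).

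To obtain (3), we precompose $j$ with diffeomorphisms of $A$.
Let $T^\circ=T\setminus Q$.
For a simple closed curve $\kappa\subset T^\circ$, take coordinates $(\theta,u,w)\in S^1\times[0,1]\times D^2$ on the part of $\nu T$ lying over an annular neighborhood of $\kappa$.
Let $\rho$ be a function equal to $0$ near $u=0$ and to $2\pi$ near $u=1$.
For integers $a,b$, the formula
\[
(\theta,u,w)\longmapsto(\theta+a\rho(u),\,u,\,e^{ib\rho(u)}w)
\]
defines a diffeomorphism of $A$ that preserves $T$.
It acts on $H_1(\partial A)$ by
\begin{equation}\label{twist}
\xi\longmapsto\xi\pm(\xi\cdot T_\kappa)(a\tilde\kappa+b\mu_T),
\end{equation}
where $T_\kappa=\kappa\times\partial D^2$ and $\tilde\kappa=\kappa\times\{1\}$.
In particular, it fixes $\mu_T$ and $\mu_Q$.

Choose simple closed curves $\kappa_1,\kappa_2\subset T^\circ$ meeting once.
The group $H_1(\partial A)$ is generated by $\mu_T,\mu_Q,\tilde\kappa_1,\tilde\kappa_2$ and loops $\xi_2,\dots,\xi_{2r}$, where $\xi_i$ passes through the first and the $i$-th plumbing region.
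The maps $\ell$ and $\ell'$ agree on $\mu_T$ and $\mu_Q$.

Taking $\kappa=\kappa_2$ and $a=0$ in \eqref{twist} adds any multiple of $\mu_T$ to $\tilde\kappa_1$ and fixes $\tilde\kappa_2$.
Next take two curves, parallel in $T$ to $\kappa_2$ and disjoint from it, that cobound an annulus containing exactly one plumbing point.
Their lifts differ by $\pm\mu_Q$.
Opposite twists along them, with $b=0$, add any multiple of $\mu_Q$ to $\tilde\kappa_1$ and fix $\tilde\kappa_2$.
Doing the same with the indices exchanged, we arrange that $\ell'=\ell$ on $\tilde\kappa_1$ and $\tilde\kappa_2$.

Finally, let $\kappa$ be a small circle around the $i$-th plumbing point, where $i\geq2$.
Then $\tilde\kappa=\pm\mu_Q$.
The map \eqref{twist} adds any prescribed element of $\Z\mu_T\oplus\Z\mu_Q$ to $\xi_i$ and fixes the other generators.
These twists give $\ell'=\ell$ on the remaining generators.
\end{proof}

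We use the following case of Kreck's stable classification theorem, in the topological category.

\begin{thm}[{\cite[Theorem 2]{Kre}}]\label{kreck}
Let $M,M'$ be compact connected topological $4$-manifolds with the same Euler characteristic, with fundamental groups identified with $\Z^2$, and with non-spin universal covers.
Let $h\colon\partial M\to\partial M'$ be an orientation-preserving homeomorphism compatible with the maps of $H_1$ to $\Z^2$.
Suppose that $M\cup_h(-M')$ has zero signature and zero Kirby--Siebenmann invariant.
Then, for some $k$, the map $h$ extends to a homeomorphism
\[
M\#k(S^2\times S^2)\longrightarrow M'\#k(S^2\times S^2).
\]
\end{thm}

Indeed, the normal $1$-type here is $B\mathrm{STop}\times T^2$.
Its fourth bordism group is $\Z\oplus\Z/2$, detected by the two stated invariants.

Choose a regular fiber $F'\subset\Int C$ and a smaller cusp neighborhood $C'\subset\Int C$ disjoint from $\nu F'$.

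\begin{prop}\label{engulf}
For some $m\geq2$, the fiber sum $\widehat X=X\#_{F'}E(m)$ contains an open set $U$ homeomorphic to $\R^4$ such that
\[
A\subset U,\qquad U\cap C'=\emptyset,\qquad \pi_1(U\setminus T)\cong\Z.
\]
\end{prop}
\begin{proof}
Join $A$ to $C$ by an arc missing $e$.
This gives an embedding in $X$ of the boundary sum $P=A\natural C$.
There is also a topological embedding of $P$ in $S^4\#X$: use $j$ to put $A$ in the summand $S^4$, keep $C$ in the summand $X$, and join them by an arc missing $e$.
Let $M$ and $M'$ be the two exteriors, and let $h$ be the identification of their boundaries with $\partial P$.

In both manifolds, the section of $N$ is disjoint from $A$ and kills the meridian of the $2$-handle of $C$.
Thus removing $C$ does not change the fundamental group of the complement of $A$, and $H_1(\partial C)$ maps trivially to that group.
By Lemmas \ref{abelian} and \ref{model}, both $M$ and $M'$ have fundamental group $\Z^2$, and $h$ is compatible with the maps to $\Z^2$.

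Both exteriors contain a sphere of square $-1$, namely $e$, so their universal covers are not spin.
Gluing $P$ to either exterior gives a manifold homeomorphic to $X$.
By additivity, their Euler characteristics, signatures and Kirby--Siebenmann invariants agree.

Apply Theorem \ref{kreck} and extend by the identity over $P$.
We get a homeomorphism
\[
\Phi\colon X\#k(S^2\times S^2)\longrightarrow S^4\#X\#k(S^2\times S^2)
\]
that equals $j$ on $A$ and the identity on $C$.
We may suppose that the stabilizations on the right are made in the summand $X$.
The preimage under $\Phi$ of the punctured summand $S^4$ is an open set
\[
U\subset W:=(X\setminus C)\#k(S^2\times S^2).
\]
It is homeomorphic to $\R^4$ and contains $A$.
Since $j(T)$ is unknotted, $\pi_1(U\setminus T)\cong\Z$.

It remains to realize the stabilizations by a fiber sum.
Choose $m\geq2$ with $2m-2\geq k$.
The complement of a regular fiber in $E(m)$ is simply connected, and its intersection form splits off $2m-2$ hyperbolic planes.
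By Freedman's theorem \cite[Theorem 1.2]{Fre}, it is homeomorphic to $V\#k(S^2\times S^2)$ for some topological manifold $V$.
Therefore $\widehat X$ is homeomorphic to
\[
\bigl((X\setminus\Int\nu F')\cup V\bigr)\#k(S^2\times S^2),
\]
by a homeomorphism that is the identity on $X\setminus\Int\nu F'$.
The complement of $A\cup C'$ in $(X\setminus\Int\nu F')\cup V$ is connected.
We can thus move the connected sum ball from $V$ into $X\setminus P$, keeping $A\cup C'$ fixed.
This gives a topological open embedding of $W$ in $\widehat X\setminus C'$ that is the identity on $A$.
The image of $U$ is the required set.
\end{proof}

\subsection{The building blocks}
Give $U$ the smooth structure inherited from $\widehat X$.
From now on, $\nu T$ denotes a thin tubular neighborhood inside $\Int A$.
Let $U_n$ and $X_n$ be the results of the surgery on $T$ that kills $\mu+n\gamma$, performed in $U$ and $\widehat X$ respectively.

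\begin{prop}\label{blocks}
Let $n\geq0$.
\begin{enumerate}
\item $U_n$ is homeomorphic to $\R^4$.
\item $X_n$ is simply connected, $b^+(X_n)>1$, and $c(X_n)=n$.
\item $X_n\setminus U_n$ contains a cusp neighborhood whose fiber is good in $X_n$.
\item The torus $T'=\beta\times\gamma$ is null-homologous in $U\setminus\Int\nu T$.
\end{enumerate}
\end{prop}
\begin{proof}
The class dual to $S^1\times\Sigma$ is defined on $\widehat X\setminus T$.
It restricts to a generator of $H^1(U\setminus T)\cong\Z$ that vanishes on $\beta$ and $\gamma$.
The one-point compactification of $U$ is a topological $S^4$.
Duality in the exterior of $T$ in this sphere shows that $T'$ bounds there.
Removing a point does not change $H_2$, which proves (4).

The curve $\gamma$ is trivial in $\pi_1(U\setminus T)\cong\Z$.
The surgery therefore turns this $S^4$ into a closed simply connected topological manifold of Euler characteristic $2$.
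By \cite{Fre} it is again $S^4$, and (1) follows.

The surgery takes place away from $N$, so $X_n=X(n)\#_{F'}E(m)$.
Now (2) follows from \eqref{cn} and \eqref{gauss}.
For (3), take $C'$.
\end{proof}

Choose a compact connected codimension zero submanifold $B_0\subset U=U_0$ whose interior contains $A$ and a $3$-chain in $U\setminus\Int\nu T$ bounding $T'$.
Let $B_n\subset U_n$ be the result of the surgery on $B_0$.
Let $B_\infty$ be the result of the surgery on $B_0$ that kills $\gamma$.

All these manifolds have the same boundary, and $B_0$ contains $Q$.
For finite $n$, the core torus of the surgery is homologous to $\pm T'$, so it is null-homologous in $B_n$.

\section{Properties}
\subsection{Divisibility}
Suppose that $B_n$, with $n$ finite, is embedded in a closed connected manifold $W$ with $b^+(W)>1$.
Let $M\subset W$ be the exterior of the core torus.
Replacing $B_n$ by $B_0$ or $B_\infty$ gives manifolds $W^0$ or $W^\infty$, and
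\[
W=M(\mu+n\gamma),\qquad W^0=M(\mu),\qquad W^\infty=M(\gamma).
\]
The core tori of $W$ and $W^0$ are null-homologous.
Hence
\[
b^+(M)=b^+(W)=b^+(W^0),\qquad b_1(W)=b_1(M)-1=b_1(W^0).
\]
Also $b^+(W^\infty)\geq b^+(M)>1$.
For each spin$^c$ structure $\s$ on $W$, Theorem \ref{mms} reads
\begin{equation}\label{surgery}
\SW_W(\s)=\pm\mathcal F(\mu,\s|_M)\pm n\,\mathcal F(\gamma,\s|_M).
\end{equation}
The first term is either zero or a single invariant of $W^0$.
The quantity $\mathcal F(\gamma,\s|_M)$ is a finite sum of invariants of $W^\infty$.

\begin{proof}[Proof of Theorem \ref{pieces}]
We prove (1) by induction on $k$, the case $k=0$ being trivial.
Let $W$ contain disjoint copies of $D,B_{n_1},\dots,B_{n_k}$, and apply \eqref{surgery} to the last one.
The manifold $W^0$ contains disjoint copies of $D$ and $Q$, so its invariants vanish by Lemma \ref{vanish}.
The manifold $W^\infty$ contains disjoint copies of $D,B_{n_1},\dots,B_{n_{k-1}}$.
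By induction, its invariants are divisible by $n_1\cdots n_{k-1}$.
Hence $n_1\cdots n_k$ divides $\SW_W(\s)$.

For (2), take the manifold $Z$ of Lemma \ref{Z} and $k$ parallel regular fibers in its nucleus.
Form the fiber sum with $X_{n_1},\dots,X_{n_k}$ along these fibers, using the tori of Proposition \ref{blocks}(3).
The result contains disjoint copies of $D,U_{n_1},\dots,U_{n_k}$.
Since $c(Z)=1$, equation \eqref{gauss} shows that its content is $n_1\cdots n_k$.
\end{proof}

\subsection{The content of an end sum}
For a supernatural number $s=\prod_p p^{s_p}$, let $R_s$ be the end sum of $s_p$ copies of $U_p$ for each prime $p$.
Here $s_p=\infty$ means countably many copies.
By Section \ref{endsums}, $R_1=\R^4$ and $R_s\natural R_t\cong R_{st}$.

\begin{thm}\label{content}
For every supernatural number $s$, we have $\delta(R_s)=s$.
\end{thm}
\begin{proof}
Let $n=p_1\cdots p_k$ be a positive integer dividing $s$, written as a product of primes.
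By (E1), $R_s$ contains the disjoint union $B$ of $B_{p_1},\dots,B_{p_k}$.
Theorem \ref{pieces}(1) shows that $n$ divides $\delta(B)$.
Since this holds for every such $n$, the number $s$ divides $\delta(R_s)$.

Conversely, let $B\subset R_s$ be a compact codimension zero submanifold.
By (E2), it embeds in $K_1\natural\cdots\natural K_k$, where $K_a\subset U_{p_a}$ and the product $p_1\cdots p_k$ divides $s$.
Theorem \ref{pieces}(2) gives a marked manifold $W$ with $c(W)=p_1\cdots p_k$ that contains disjoint copies of $D,K_1,\dots,K_k$.
Each of these submanifolds has connected boundary, so the complement of their union is connected.
Joining the $K_a$ by arcs embeds their boundary sum in $W\setminus D$.
Thus $\delta(B)$ divides $p_1\cdots p_k$, and hence divides $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $s$ divides $t$, then $R_s$ is the end sum of a subfamily of the summands of $R_t$.
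So (1) implies (2), by (E1).
Clearly (2) implies (3).
Finally, (3) implies (1) by \eqref{monotone} and Theorem \ref{content}.
\end{proof}

\subsection{The monoid and the order}
For a set $S$ of primes, write $\pi_S=\prod_{p\in S}p$.

\begin{proof}[Proof of Corollary \ref{free}]
Choose continuum many infinite sets of primes with pairwise finite intersections.
In any finite subfamily, each set contains a prime belonging to none of the others.
The corresponding numbers $\pi_S$ therefore freely generate a commutative monoid.
Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poset}]
By Theorem \ref{main}, $R_{\pi_S}\leq R_{\pi_{S'}}$ if and only if $S\subset S'$.
So the power set of a countably infinite set embeds in the order.

Conversely, there are only countably many oriented diffeomorphism types of compact $4$-manifolds.
Send $R\in\cR$ to the set of those that embed in $R$.
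By the definition of $\leq$, this is an order embedding of the compact equivalence classes in the power set of a countable set.
\end{proof}

\begin{ex}
Every countable partially ordered set occurs among the compact equivalence classes, since it embeds in its own power set.
In particular, the order does not embed in any finite product of linearly ordered sets.
\end{ex}

\begin{ex}
Fix a prime $p$ and an integer $k\geq0$.
The end sum of $k+1$ copies of $U_p$ does not embed in the end sum of $k$ copies of $U_p$ and infinitely many copies of $U_q$ for every prime $q\neq p$.
In fact, a compact subset of it already fails to embed.
\end{ex}

\begin{rem}
We have computed $\delta$ only on the submonoid formed by the $R_s$.
We do not claim that it is multiplicative on all of $\cR$.
\end{rem}

\subsection{An application}
Bauer's connected sum theorem \cite{Bau} has the following consequence.
Suppose that each of two closed connected $4$-manifolds has $b_1=0$, has $b^+\equiv3\pmod4$, and has an odd Seiberg--Witten invariant of virtual dimension zero.
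Then their connected sum has a nonzero Bauer--Furuta invariant.
This allows us to supply $D$ by a connected sum.

\begin{proof}[Proof of Theorem \ref{k3}]
Suppose that $B_n$, with $n$ even, embeds in a manifold $W$ satisfying the stated conditions.
Let $\s$ have virtual dimension zero and odd invariant.
By \eqref{surgery}, $W^0$ has a spin$^c$ structure $\s^0$ with odd invariant that agrees with $\s$ on $M$.

The two core tori are null-homologous, so the rational intersection forms of $W$ and $W^0$ are both the nondegenerate quotient of the form of $M$.
It follows that $c_1(\s^0)^2=c_1(\s)^2$.
The Euler characteristics and signatures also agree, so $\s^0$ has virtual dimension zero.
Moreover, $b_1(W^0)=0$ and $b^+(W^0)\equiv3\pmod4$.

The number $b^+(Z)$ is odd, and a fiber sum with $E(3)$ in the nucleus of $Z$ increases it by $6$.
Let $Z'$ be whichever of $Z$ and this fiber sum has $b^+\equiv3\pmod4$.
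Then $Z'$ is simply connected and contains $D$.
By Taubes's theorems and Theorem \ref{product}, it has an odd invariant of virtual dimension zero.

Bauer's theorem shows that $W^0\#Z'$ has a nonzero Bauer--Furuta invariant.
But this manifold contains disjoint copies of $Q$ and $D$, which contradicts Lemma \ref{vanish} and Theorem \ref{sphere}.

For the last assertion, $R_2\cong U_2$ embeds in $X_2$, and $c(X_2)=2$.
A homotopy K3 surface has $b^+=3$, and its spin structure has virtual dimension zero and odd invariant \cite{MS}.
It therefore contains no copy of $B_2$.
\end{proof}

\end{document}
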